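\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.3in]{geometry}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}
\usepackage{thmtools}
\usepackage{thm-restate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{prob}{Problem}

\newcommand{\odd}{\mathrm{odd}}
\newcommand{\la}{\mathrm{la}}
\newcommand{\eps}{\varepsilon}

\title{Asymptotically Optimal Path and Cycle Odd-Covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The path odd-cover number $p_2(G)$ is the least number of paths in the complete graph on $V(G)$ whose edge sets sum to $E(G)$ modulo $2$. If $G$ has maximum degree $\Delta$ and $v_{\odd}$ vertices of odd degree, then $p_2(G)\geq\max\{v_{\odd}/2,\Delta/2\}$. We prove that
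\[p_2(G)\leq\max\left\{v_{\odd}/2,\ \Delta/2+O(\log^8\Delta)\right\},\]
and that $\Delta/2+O(\log^8\Delta)$ cycles suffice to odd-cover an Eulerian graph. For Eulerian graphs, the best previous bound in both problems was $\lceil 3\Delta/4\rceil$.

The proof also shows that every graph has linear arboricity at most $\Delta/2+O(\log^8\Delta)$. The smallest error term previously known in terms of $\Delta$ alone was $O(\sqrt{\Delta}\log^4\Delta)$. Our main tool is a nibble in which near-regularity is restored after every step without discarding any vertex.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Akiyama, Exoo, and Harary~\cite{AEH} conjectured that the edges of a graph $G$ of maximum degree $\Delta$ can be partitioned into $\lceil(\Delta+1)/2\rceil$ linear forests, that is, forests whose components are paths. The least size of such a partition is the \emph{linear arboricity} $\la(G)$. Alon~\cite{Alon} proved that $\la(G)\leq\Delta/2+o(\Delta)$. The error term was later reduced to $O(\Delta^{2/3-\alpha})$, for some $\alpha>0$, by Ferber, Fox, and Jain~\cite{FFJ}, and to $O(\sqrt\Delta\log^4\Delta)$ by Lang and Postle~\cite{LP}. Degrees in a random subgraph fluctuate by about $\sqrt\Delta$, which makes this a natural barrier for probabilistic arguments. Christoph, Dragani\'c, Gir\~ao, Hurley, Michel, and M\"uyesser~\cite{CDGHMM} passed the barrier for graphs that are not too sparse, by proving that $\la(G)\leq\Delta/2+O(\log n)$ for $n$-vertex graphs.

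Borgwardt, Buchanan, Culver, Frederickson, Rombach, and Yoo~\cite{BBCFRY} introduced a parameter that lies between linear arboricity and the path decomposition number of Gallai's conjecture (see~\cite{Lovasz}). A \emph{path odd-cover} of $G$ is a collection of paths in the complete graph on $V(G)$ in which the pairs used an odd number of times are exactly the edges of $G$. Its least possible size is denoted by $p_2(G)$. If $G$ is \emph{Eulerian}, meaning that all its degrees are even, then $c_2(G)$ is defined in the same way with cycles in place of paths. Writing $v_{\odd}(G)$ for the number of vertices of odd degree, one has $p_2(G)\geq\la(G)$ and
\begin{equation}\label{eq:lower}
p_2(G)\geq\max\left\{\frac{v_{\odd}(G)}2,\left\lceil\frac{\Delta(G)}2\right\rceil\right\},\qquad c_2(G)\geq\frac{\Delta(G)}2 .
\end{equation}
The main upper bounds of~\cite{BBCFRY} are within a factor of $2$ of these.

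\begin{thm}[\cite{BBCFRY}]\label{thm:old}
Every graph $G$ satisfies $p_2(G)\leq\max\{v_{\odd}(G)/2,\,2\lceil\Delta(G)/2\rceil\}$. If $G$ is Eulerian, then $c_2(G)\leq\Delta(G)$.
\end{thm}

Borgwardt, Dvo\v r\'ak, Frederickson, Nix, and Yoo~\cite{BDFNY} lowered the factor to about $3/2$. They proved that
\begin{equation}\label{eq:threequarters}
p_2(G)\leq\max\left\{\frac{v_{\odd}(G)}2,\left\lceil\frac{v_{\odd}(G)/2+6\lceil\Delta(G)/2\rceil}4\right\rceil\right\},
\end{equation}
and that $p_2(G)$ and $c_2(G)$ are at most $\lceil3\Delta(G)/4\rceil$ when $G$ is Eulerian. To our knowledge, these are the best bounds of this kind to date. The same authors conjectured that both parameters are at most $\Delta(G)/2+O(1)$ for Eulerian graphs.

\subsection{Contributions}

Our main result is that the lower bound~\eqref{eq:lower} on $p_2(G)$ is tight for every graph, up to an additive term that is polylogarithmic in the maximum degree.

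\begin{restatable}{thm}{MainPath}\label{thm:path}
There is an absolute constant $C$ such that every graph $G$ of maximum degree $\Delta\geq2$ satisfies
\[p_2(G)\leq\max\left\{\frac{v_{\odd}(G)}2,\ \frac\Delta2+C\log^8\Delta\right\}.\]
\end{restatable}

Two consequences follow at once.

\begin{cor}\label{cor:exact}
Let $G$ be an $n$-vertex graph of maximum degree $\Delta\geq2$, and let $C$ be as in Theorem~\ref{thm:path}.
\begin{enumerate}[(i)]
\item If $v_{\odd}(G)\geq\Delta+2C\log^8\Delta$, then $p_2(G)=v_{\odd}(G)/2$.
\item If $n\geq\Delta+2C\log^8\Delta$, then $p_2(G)\leq n/2$.
\end{enumerate}
\end{cor}

Theorem~\ref{thm:old} and~\eqref{eq:threequarters} need $v_{\odd}(G)\geq2\Delta$ to give the equality in (i), and the equality fails when $v_{\odd}(G)<\Delta$. Part (ii) confirms the conjecture $p_2(G)\leq\lceil n/2\rceil$ of~\cite{BBCFRY}, the odd-cover form of Gallai's conjecture, unless some vertex is adjacent to all but $O(\log^8n)$ others. In~\cite{BBCFRY} it was verified for maximum degree up to about $n/2$.

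The same construction applies to cycles and to linear forests.

\begin{restatable}{thm}{MainCycle}\label{thm:cycle}
Every Eulerian graph $G$ of maximum degree $\Delta\geq2$ satisfies $c_2(G)\leq\Delta/2+O(\log^8\Delta)$.
\end{restatable}

\begin{restatable}{thm}{MainLA}\label{thm:la}
Every graph $G$ of maximum degree $\Delta\geq2$ satisfies $\la(G)\leq\Delta/2+O(\log^8\Delta)$.
\end{restatable}

Theorems~\ref{thm:path} and~\ref{thm:cycle} prove the conjecture of~\cite{BDFNY} with $O(\log^8\Delta)$ in place of $O(1)$. Theorem~\ref{thm:la} improves the bound of~\cite{LP} and passes the square-root barrier with no assumption on $n$. The bound of~\cite{CDGHMM} on $\la(G)$ remains stronger when $\log n=o(\log^8\Delta)$. Our constants are large, so the earlier results also remain stronger for small $\Delta$.

As in~\cite{CDGHMM}, we remove one linear forest at a time and make sure that no vertex is an endpoint too often. There the forests come from rotations. Ours come from a version of R\"odl's nibble~\cite{Rodl}, which we develop in Section~\ref{sec:nibble}. A step of the nibble at degree $d$ disturbs the degrees by roughly $\sqrt d$. We show that deleting a small proportion of the edges, and no vertices, brings the disturbance down to $O(\log^3\Delta)$. This amounts to a Hall-type condition for every vertex set. There are too many sets to treat individually, so we approximate each one using a small random sample of its vertices.

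Approximation by samples and the counting of linked sets go back to Sapozhenko~\cite{Sap}; see also~\cite{AKK} for sampling in cut problems. Goel, Kapralov, and Khanna~\cite{GKK} verified Hall's condition in random subgraphs of regular bipartite graphs by counting cuts. Regularization lemmas that are allowed to discard vertices appear in~\cite{CJMM,MMPS}.

In Section~\ref{sec:forests}, we iterate the nibble to find a linear forest whose endpoints avoid a given set and are sparse in every neighborhood. In Section~\ref{sec:upper}, we join the components of such forests using edges of the complete graph, as in~\cite{BBCFRY}, and prove Theorems~\ref{thm:path} and~\ref{thm:la}. Section~\ref{sec:cycles} treats cycles, and Section~\ref{sec:open} lists some open problems.

\section{A nibble that preserves near-regularity}\label{sec:nibble}

The goal of this section is Proposition~\ref{prop:nibble}, which performs one step of the nibble. After collecting some standard tools, we analyze a random matching, fix an outcome that behaves well on a restricted family of cuts, and then pass from this family to all cuts.

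Graphs are finite and simple, logarithms are natural, and $\oplus$ denotes symmetric difference. In Sections~\ref{sec:nibble} and~\ref{sec:forests}, $\Delta$ is an integer larger than a suitable absolute constant, and
\[L=\log\Delta,\qquad\eps=1/L.\]
The constants $C_1,C_2,\dots$ and all constants implied by $O(\cdot)$ are absolute. We write $E(X,Y)$ for the set of edges between $X$ and $Y$, and $e(X,Y)$ for its size.

\subsection{Tools}

We use Chernoff's bound in the following form.

\begin{lem}\label{lem:chernoff}
Let $Z$ be a sum of independent $[0,1]$-valued random variables, let $\mu=\mathbb EZ$, and let $0<\theta\leq1$ and $s>0$. Each of the events $Z\geq(1+\theta)\mu+s/\theta$ and $Z\leq(1-\theta)\mu-s/\theta$ has probability at most $e^{-s}$.
\end{lem}

\begin{proof}
Since $e^x\leq1+x+x^2$ for $|x|\leq1$, we have $\mathbb Ee^{\pm\theta Z}\leq e^{(\pm\theta+\theta^2)\mu}$. Apply Markov's inequality.
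\end{proof}

\begin{lem}\label{lem:lll}
Let $N\geq4$. Consider finitely many events determined by independent random variables, each event having a positive integer \emph{order}. Suppose that, for every $k$, each event of order $k$ involves at most $kN$ variables and has probability at most $N^{-4k}$, and each variable is involved in at most $N^k$ events of order $k$. Then with positive probability none of the events occurs.
\end{lem}

\begin{proof}
Give each event of order $k$ the weight $x=N^{-3k}$. The events involving a fixed variable have total weight at most $\sum_{k\geq1}N^{-2k}\leq2N^{-2}$. For an event of order $k$, the product of $1-x$ over all events sharing a variable with it is therefore at least $\exp(-2\cdot kN\cdot2N^{-2})\geq N^{-k}$. So the probability of each event is at most its weight times this product, which is the hypothesis of the Lov\'asz Local Lemma~\cite[Lemma~5.1.1]{AS}.
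\end{proof}

The next lemma is the bipartite factor theorem, a special case of Hoffman's circulation theorem (see~\cite[Chapter~11]{Schrijver}).

\begin{lem}\label{lem:factor}
Let $0\leq g\leq h$ be integers. A bipartite graph with parts $A$ and $B$ has a spanning subgraph with all degrees in $[g,h]$ if and only if all $X\subseteq A$ and $Y\subseteq B$ satisfy
\[g|X|\leq h|Y|+e(X,B\setminus Y)\quad\text{and}\quad g|Y|\leq h|X|+e(A\setminus X,Y).\]
\end{lem}

\subsection{A random matching}

Our digraphs have no loops or parallel arcs, but may have pairs of opposite arcs. For integers $d$ and $r$, a \emph{$(d,r)$-digraph} is a digraph whose indegrees and outdegrees all lie in $[d-r,d]$. For the rest of this section, fix a $(d,r)$-digraph $D$ with
\begin{equation}\label{eq:range}
L^6\leq d\leq\Delta\qquad\text{and}\qquad0\leq r\leq\eps d,
\end{equation}
and put $\gamma=\eps^2+r/d$, so that $\gamma\leq2\eps$.

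Let $H$ be the bipartite graph with parts $A=\{v^{out}:v\in V(D)\}$ and $B=\{v^{in}:v\in V(D)\}$ that has an edge $u^{out}v^{in}$ for each arc $uv$. We identify the arcs of $D$ with the edges of $H$. Two arcs \emph{touch} if they have a common end in $D$. Each arc touches at most $4d$ arcs, including itself. A \emph{matching} of $D$ is a set of arcs no two of which touch.

Let $p=\eps/d$. For each arc $f$, let $\xi_f$ equal $1$ with probability $p$ and $0$ otherwise, independently. Call $f$ \emph{active} if $\xi_f=1$. Let $M$ be the matching formed by the active arcs that touch no other active arc. Let $H'$ be obtained from $H$ by deleting $u^{out}$ and $v^{in}$ for every $uv\in M$, and denote its parts by $A'$ and $B'$.

We call a set $E\subseteq E(H)$ \emph{$s$-typical} if both
\[\bigl|\,d|E\cap M|-\eps|E|\,\bigr|\qquad\text{and}\qquad\bigl|\,|E\cap E(H')|-(1-2\eps)|E|\,\bigr|\]
are at most $50(\eps^2|E|+Lsd)$.

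\begin{lem}\label{lem:typical}
For every $E\subseteq E(H)$ and $s\geq1$, the set $E$ is $s$-typical with probability at least $1-13e^{-s}$.
\end{lem}

\begin{proof}
We start with an estimate for pairs of active arcs. Let $\alpha_{fg}\geq0$ be given for all ordered pairs of arcs, with $\alpha_{gg}=0$ and $\sum_f\alpha_{fg}\leq4d$ for every $g$. Put
\[\alpha=\sum_{f,g}\alpha_{fg}\qquad\text{and}\qquad Z=\sum_f\xi_f\min\Bigl\{1,\sum_g\alpha_{fg}\xi_g\Bigr\}.\]
We claim that
\begin{equation}\label{eq:pairs}
Z\leq4p^2\alpha+3s\quad\text{with probability at least }1-3e^{-s}.
\end{equation}
Order the arcs, and let $b_f=\min\{1,\sum_{g<f}\alpha_{fg}\xi_g\}$ and $b'_f=\min\{1,\sum_{g>f}\alpha_{fg}\xi_g\}$. Conditional on the variables $\xi_g$ with $g<f$, the mean of $e^{\xi_fb_f}$ is $1+p(e^{b_f}-1)\leq e^{2pb_f}$. Hence $\mathbb E\exp(\sum_f(\xi_f-2p)b_f)\leq1$, and so $\sum_f\xi_fb_f\leq2p\sum_fb_f+s$ with probability at least $1-e^{-s}$. Reversing the order gives the same statement for $b'_f$. When both hold, $Z\leq2pZ'+2s$, where $Z'=\sum_g\xi_g\sum_f\alpha_{fg}$. Lemma~\ref{lem:chernoff}, applied to $Z'/(4d)$ with $\theta=1$, gives $Z'\leq2p\alpha+4ds$ with probability at least $1-e^{-s}$. As $8pd\leq1$, this proves~\eqref{eq:pairs}.

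Next, give each arc $f$ a weight $w_f\in[0,1]$, and let $W=\sum_fw_f$. We claim that
\begin{equation}\label{eq:weights}
\Bigl|\sum_{f\in M}w_f-pW\Bigr|\leq17\eps pW+2Ls\quad\text{with probability at least }1-5e^{-s}.
\end{equation}
By Lemma~\ref{lem:chernoff} with $\theta=\eps$, the weight of the active arcs is within $\eps pW+Ls$ of $pW$ with probability at least $1-2e^{-s}$. Set $\alpha_{fg}=w_f$ if $f$ and $g$ are distinct and touch, and $\alpha_{fg}=0$ otherwise. The active arcs outside $M$ have total weight at most $Z$. Since $\alpha\leq4dW$, the bound in~\eqref{eq:pairs} is at most $16\eps pW+3s$, and~\eqref{eq:weights} follows.

Taking $w$ to be the indicator function of $E$ in~\eqref{eq:weights} gives the first condition for typicality. It also gives $|E\cap M|\leq\eps^2|E|+2Ls$, since $d\geq L^6$.

For the second condition, let $\deg_E(z)$ be the number of edges of $E$ at $z\in V(H)$. Give each edge $f=xy$ of $H$ the weight $w_f=(\deg_E(x)+\deg_E(y))/(2d)$. Then $W=\sum_z\deg_E(z)\deg_H(z)/(2d)$ lies between $(1-\eps)|E|$ and $|E|$. Moreover,
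\[|E\setminus E(H')|=2d\sum_{f\in M}w_f-J,\]
where $J$ counts the edges of $E$ that lose both ends. By~\eqref{eq:weights}, the first term on the right is within $36\eps^2|E|+4Lsd$ of $2\eps|E|$.

To bound $J$, set $\alpha_{fg}=1/d$ if $f\neq g$ and an edge of $E$ joins the end of $f$ in $A$ to the end of $g$ in $B$. Set $\alpha_{fg}=0$ otherwise. Then $\sum_f\alpha_{fg}\leq d$ and $\alpha\leq d|E|$. The edges of $M$ have distinct ends in $B$, so $\sum_{g\in M}\alpha_{fg}\leq1$ for every $f$. Thus, by~\eqref{eq:pairs},
\[J=|E\cap M|+d\sum_{f,g\in M}\alpha_{fg}\leq|E\cap M|+dZ\leq5\eps^2|E|+Lsd.\]
This gives the second condition. We applied~\eqref{eq:weights} twice and~\eqref{eq:pairs} once more, so the failure probability is at most $13e^{-s}$.
\end{proof}

\subsection{Fingerprints}

A set $K\subseteq V(H)$ is \emph{linked} if it induces a connected subgraph of $H^7$, the graph in which two vertices are adjacent when their distance in $H$ is at most $7$. A \emph{fingerprint of order $k\geq1$} is a pair $(K,T)$, where $K$ is a linked set of size $k$ and $T\subseteq K$. It determines the set
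\[\Gamma(T)=\{z\in V(H):|N_H(z)\cap T|\geq50L\}.\]
These notions do not depend on $M$.

For $z\in V(H)$, let $E_z$ be the set of edges of $H$ with an end in $N_H(z)$. A \emph{test family} is a family $\mathcal E$ of sets of arcs in which every set has at most $\Delta^2$ arcs and every arc lies in at most $\Delta^2$ sets.

\begin{lem}\label{lem:good}
For every test family $\mathcal E$, some outcome $M$ has the following properties.
\begin{enumerate}[(i)]
\item Every member of $\mathcal E$ and every set $E_z$ is $50L$-typical.
\item For every fingerprint $(K,T)$ of order $k$, with $X=\Gamma(T)\cap A$ and $Y=\Gamma(T)\cap B$, the four sets $E_H(X,B\setminus Y)$, $E_H(A\setminus X,Y)$, $E_H(X,B)$, and $E_H(A,Y)$ are $50Lk$-typical.
\end{enumerate}
\end{lem}

\begin{proof}
We apply Lemma~\ref{lem:lll} with $N=\Delta^{10}$. The failure of (i) for one set is an event of order $1$, and the failure of (ii) for one fingerprint of order $k$ is an event of order $k$. By Lemma~\ref{lem:typical}, an event of order $k$ has probability at most $52\Delta^{-50k}\leq N^{-4k}$.

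Call two arcs \emph{close} if some arc touches both. Each arc $f$ is close to at most $16\Delta^2$ arcs, and their variables determine whether $f\in M$ and whether $f\in E(H')$. Each set $E_z$ has at most $\Delta^2$ arcs, and each arc lies in $E_z$ for at most $2\Delta$ vertices $z$. So an event from (i) involves at most $16\Delta^4$ variables, and each variable is involved in at most $16\Delta^2(\Delta^2+2\Delta)$ such events.

The four sets in (ii) are contained in $\bigcup_{z\in K}E_z$. The event for $(K,T)$ therefore involves at most $16k\Delta^4$ variables, and it involves a given variable only if $K$ contains one of at most $32\Delta^3$ particular vertices. The graph $H^7$ has maximum degree at most $2\Delta^7$, and there are at most $4^{k-1}$ rooted plane trees on $k$ vertices. Hence each vertex lies in at most $(8\Delta^7)^{k-1}$ linked sets of size $k$, and each variable is involved in at most $32\Delta^3\cdot2^k(8\Delta^7)^{k-1}$ events of order $k$ from (ii). The hypotheses of Lemma~\ref{lem:lll} follow.
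\end{proof}

From now on, fix an outcome $M$ as in Lemma~\ref{lem:good}. For $z\in V(H')$, define
\[\nu(z)=(1-\eps)d-\deg_{H'}(z).\]
We have $\deg_{H'}(z)=\deg_H(z)-|E_z\cap M|$ and $(d-r)^2\leq|E_z|\leq d^2$. By Lemma~\ref{lem:good}(i), $|\nu(z)|=O(r+\eps^2d+L^2)$. Since $L^2\leq\eps^2d$, there is a constant $C_1$ such that
\begin{equation}\label{eq:nu}
|\nu(z)|\leq C_1\gamma d\qquad\text{for all }z\in V(H').
\end{equation}
In particular, $H'$ has minimum degree at least $7d/8$.

For $S\subseteq V(H')$, let $\partial_A(S)=e_{H'}(S\cap A,B'\setminus S)$ and $\partial_B(S)=e_{H'}(A'\setminus S,S\cap B)$. Their sum $\partial(S)$ is the number of edges of $H'$ leaving $S$. Define
\[\Phi(S)=\sum_{z\in S\cap A}\nu(z)-\sum_{z\in S\cap B}\nu(z).\]
The edges inside $S$ cancel in this expression, so
\begin{equation}\label{eq:phi}
\Phi(S)=(1-\eps)d\bigl(|S\cap A|-|S\cap B|\bigr)-\partial_A(S)+\partial_B(S).
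\end{equation}
We need both descriptions of $\Phi$. By~\eqref{eq:nu}, adding or removing one vertex changes $\Phi$ by only $O(\gamma d)$. By~\eqref{eq:phi}, an upper bound on $\Phi$ is a Hall-type inequality. We first prove such a bound for the sets that come from fingerprints.

\begin{lem}\label{lem:container}
Let $(K,T)$ be a fingerprint of order $k$, and let $S=\Gamma(T)\cap V(H')$. Then
\[\Phi(S)\leq\bigl(1+O(\eps^2)\bigr)r|S\cap A|+O\bigl(\eps^2\partial(S)+L^2kd\bigr).\]
\end{lem}

\begin{proof}
Let $X=\Gamma(T)\cap A$ and $Y=\Gamma(T)\cap B$. Let $P=E_H(X,B\setminus Y)$ and $Q=E_H(A\setminus X,Y)$, and put $\zeta=\eps^2(|P|+|Q|)+L^2kd$. The degree bounds in $H$ give $(d-r)|X|\leq e_H(X,Y)+|P|$ and $d|Y|\geq e_H(X,Y)+|Q|$, so
\[d(|X|-|Y|)\leq|P|-|Q|+r|X|.\]
An edge of $M$ between $X$ and $Y$ removes one vertex from each of these sets. As $P$ and $Q$ are $50Lk$-typical,
\begin{align*}
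d\bigl(|S\cap A|-|S\cap B|\bigr)&=d(|X|-|Y|)-d|P\cap M|+d|Q\cap M|\\
&\leq(1-\eps)(|P|-|Q|)+r|X|+O(\zeta).
\end{align*}
Typicality also gives $\partial_A(S)=(1-2\eps)|P|+O(\zeta)$ and $\partial_B(S)=(1-2\eps)|Q|+O(\zeta)$. We substitute these estimates into~\eqref{eq:phi}. Since $(1-\eps)^2-(1-2\eps)=\eps^2$, the result is
\[\Phi(S)\leq(1-\eps)r|X|+O(\zeta).\]
The estimates for $\partial_A(S)$ and $\partial_B(S)$ also show that $|P|+|Q|=O(\partial(S)+L^2kd)$, so $\zeta=O(\eps^2\partial(S)+L^2kd)$. Finally, the typicality of $E_H(X,B)$ gives
\[|S\cap A|=|X|-|E_H(X,B)\cap M|\geq(1-\eps-50\eps^2)|X|-O(L^2k).\]
Thus $(1-\eps)|X|\leq(1+O(\eps^2))|S\cap A|+O(L^2k)$, and the lemma follows because $r\leq d$.
\end{proof}

Call a set $S\subseteq V(H')$ \emph{solid} if $H'[S]$ is connected, $S\cap B\neq\emptyset$, and every vertex of $S\cap B$ has at least $d/2$ neighbors in $S$. Every solid set is approximated by a fingerprint much smaller than itself.

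\begin{lem}\label{lem:approx}
For every solid set $S$, there is a fingerprint $(K,T)$ of order $O(L|S|/d)$ such that
\[\bigl|S\oplus(\Gamma(T)\cap V(H'))\bigr|\leq\frac{16\,\partial(S)+6|S|}d.\]
\end{lem}

\begin{proof}
Put each vertex of $S$ into $T$ independently with probability $100L/d$. Call $z\in V(H')$ \emph{misplaced} if it lies in exactly one of $S$ and $\Gamma(T)$. Call it \emph{settled} if it is incident with fewer than $d/8$ of the edges counted by $\partial(S)$. At most $16\,\partial(S)/d$ vertices of $H'$ are not settled.

Recall that $H'$ is an induced subgraph of $H$ of minimum degree at least $7d/8$. For a settled vertex $z$, the mean of $|N_H(z)\cap T|$ is therefore at least $75L$ if $z\in S$, and at most $13L$ if $z\notin S$. Apply Lemma~\ref{lem:chernoff} with $s=2L$, taking $\theta=1/6$ in the first case and $\theta=1$ in the second. In both cases, $z$ is misplaced with probability at most $\Delta^{-2}$. Only the at most $2d|S|$ vertices of $S\cup N_H(S)$ can be misplaced, so the expected number of misplaced settled vertices is at most $2|S|/d$. By Markov's inequality, we can fix $T$ so that this number is at most $6|S|/d$ and $|T|\leq300L|S|/d$.

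It remains to extend $T$ to a small linked set. Let $K_0$ be a maximal subset of $S\cap B$ whose members have pairwise disjoint neighborhoods in $S$. Then $1\leq|K_0|\leq2|S|/d$. Every vertex of $S\cap B$ is within distance $2$ of $K_0$, so every vertex of $S$ is within distance $3$ of $K_0$. Assign to each vertex of $S$ a nearest member of $K_0$. The members assigned to adjacent vertices are at distance at most $7$. Since $H'[S]$ is connected, $K_0$ is linked, and hence so is $K=K_0\cup T$.
\end{proof}

\subsection{Restoring near-regularity}

The \emph{contraction} $D/M$ is defined as follows. For each $uv\in M$, delete all arcs leaving $u$ and all arcs entering $v$, and identify $u$ with $v$. Then delete any loops. The bipartite graph associated with $D/M$ is thus $H'$ without the edges $v^{out}u^{in}$ for $uv\in M$. These omitted edges are pairwise disjoint.

\begin{prop}\label{prop:nibble}
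There is a constant $C_3\geq1$ with the following property. Let $D$ be a $(d,r)$-digraph satisfying~\eqref{eq:range}, let $\gamma=\eps^2+r/d$, and let $\mathcal E$ be a test family. Then $D$ has a matching $M$ such that
\begin{enumerate}[(i)]
\item $|E\cap M|\geq(\eps-50\eps^2)|E|/d-2500L^2$ for every $E\in\mathcal E$;
\item $D/M$ contains a spanning $(d',r')$-digraph for some integers $d'$ and $r'$ with
\[(1-\eps-C_3\gamma)d\leq d'\leq(1-\eps)d\qquad\text{and}\qquad0\leq r'\leq r+C_3L^3.\]
\end{enumerate}
\end{prop}

\begin{proof}
Take $M$ from Lemma~\ref{lem:good}. Then (i) holds by typicality.

Let $S$ be a solid set with $|S\cap B|\leq|S\cap A|=m$. Take a fingerprint $(K,T)$ of order $O(Lm/d)$ from Lemma~\ref{lem:approx}, and put $\widehat S=\Gamma(T)\cap V(H')$ and $t=|S\oplus\widehat S|$. Then $dt=O(\partial(S)+m)$, and
\[\Phi(S)\leq\Phi(\widehat S)+C_1\gamma dt,\qquad|\widehat S\cap A|\leq m+t,\qquad\partial(\widehat S)\leq\partial(S)+dt.\]
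Apply Lemma~\ref{lem:container} to $\widehat S$, and use $\eps^2\leq\gamma$ and $rt\leq\gamma dt$. We obtain a constant $C_2\geq C_1$ such that every such $S$ satisfies
\begin{equation}\label{eq:allsets}
\Phi(S)\leq C_2\gamma\,\partial(S)+\bigl((1+C_2\gamma)r+C_2L^3\bigr)m.
\end{equation}

Set $d'=\lfloor(1-\eps-C_2\gamma)d\rfloor$ and $r^*=r+\lceil C_2L^3\rceil$. Since $\Delta$ is large, $C_2\gamma\leq1$ and $r^*\leq d/2\leq d'$. By~\eqref{eq:nu}, $H'$ has minimum degree at least $d'$. We claim that $H'$ has a spanning subgraph with all degrees in $[d'-r^*,d']$.

Suppose not, and apply Lemma~\ref{lem:factor}. The properties in Lemma~\ref{lem:good} are symmetric in $A$ and $B$, so we may assume that the first of the two inequalities in Lemma~\ref{lem:factor} fails. That is, some $S\subseteq V(H')$ satisfies
\begin{equation}\label{eq:violation}
d'\bigl(|S\cap A|-|S\cap B|\bigr)>\partial_A(S)+r^*|S\cap A|.
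\end{equation}
Choose $S$ minimal under inclusion, and let $m=|S\cap A|$. Clearly $|S\cap B|<m$. Both sides of~\eqref{eq:violation} are additive over the components of $H'[S]$, so $H'[S]$ is connected. If $S\cap B$ were empty, then we would have $\partial_A(S)\geq d'm$, contrary to~\eqref{eq:violation}. If some vertex of $S\cap B$ had at most $d'$ neighbors in $S$, then removing it from $S$ would preserve~\eqref{eq:violation}. Hence $S$ is solid.

Now~\eqref{eq:phi} and~\eqref{eq:allsets} give
\begin{align*}
(1-\eps)d\bigl(|S\cap A|-|S\cap B|\bigr)&=\partial_A(S)-\partial_B(S)+\Phi(S)\\
&\leq(1+C_2\gamma)\bigl(\partial_A(S)+r^*m\bigr).
\end{align*}
Since $(1+C_2\gamma)d'\leq(1-\eps)d$, this contradicts~\eqref{eq:violation} and proves the claim.

Omitting the edges that become loops lowers each degree by at most $1$. So (ii) holds with $r'=r^*+1$ and a suitable constant $C_3$.
\end{proof}

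\section{Linear forests with scattered endpoints}\label{sec:forests}

We construct our forests in two stages. In Section~\ref{sec:firstforest}, repeated contraction produces a spanning linear forest with few endpoints in every neighborhood. In Section~\ref{sec:moving}, we move the endpoints away from a prescribed set and remove the assumption on the minimum degree.

\subsection{A first forest}\label{sec:firstforest}

\begin{lem}\label{lem:firstforest}
Let $G$ be a graph with all degrees in $[\Delta-12,\Delta]$, and let $U\subseteq V(G)$ contain at most $\Delta/4$ neighbors of each vertex. Then $G$ has a spanning linear forest $F$ and a matching $M^*\subseteq E(F)$ with no end in $U$ such that, for every vertex $v$,
\begin{enumerate}[(i)]
\item only $O(L^6)$ vertices of $N_G(v)$ have degree less than $2$ in $F$;
\item at least $\Delta/(5L)$ edges of $M^*$ have an end in $N_G(v)$.
\end{enumerate}
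\end{lem}

\begin{proof}
Orient $G$ so that indegree and outdegree differ by at most $1$ at each vertex. This gives a $(d_0,r_0)$-digraph $D_0$ with $d_0=\lceil\Delta/2\rceil$ and $r_0=7$. As long as $d_i\geq2C_3L^6$, apply Proposition~\ref{prop:nibble} to $D_i$, with a test family described below. We obtain a matching $M_i$ and a spanning $(d_{i+1},r_{i+1})$-digraph $D_{i+1}$ of $D_i/M_i$. Condition~\eqref{eq:range} holds at each application. Indeed, $1\leq d_i\leq(1-\eps)^i\Delta$ implies $i\leq L^2$, and so
\[r_i\leq7+C_3L^5\leq2C_3L^5\leq\eps d_i.\]

Let $I$ be the first index with $d_I<2C_3L^6$, so that $1\leq I\leq L^2+1$. Put $\gamma_i=\eps^2+r_i/d_i$. Since $d_{I-1-j}\geq2C_3L^6(1-\eps)^{-j}$, we have
\[\sum_{i<I}\gamma_i\leq I\eps^2+\eps\sum_{j\geq0}(1-\eps)^j\leq3.\]
As $1-\eps-C_3\gamma_i\geq(1-\eps)e^{-4C_3\gamma_i}$, it follows that $d_I\geq e^{-12C_3}(1-\eps)^Id_0$. Therefore
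\begin{equation}\label{eq:decay}
(1-\eps)^I\Delta=O(L^6).
\end{equation}

We view the vertices of $D_i$ as directed paths of $D_0$ that partition $V(G)$. An arc of $D_i$ is then an arc of $D_0$ from the last vertex of one path to the first vertex of another, and contracting it concatenates the two paths. Let $F$ be the linear forest formed by the vertices of $D_I$. Let $M^*$ consist of the edges of $M_0$ with no end in $U$.

For $v\in V(G)$, let $\mathcal P_i(v)$ and $\mathcal Q_i(v)$ be the sets of paths in $V(D_i)$ whose last vertex and whose first vertex, respectively, lies in $N_G(v)$. The test family for $D_i$ contains, for every $v$, the set of arcs with tail in $\mathcal P_i(v)$ and the set of arcs with head in $\mathcal Q_i(v)$. For $i=0$ it also contains, for every $v$, the set $E^*_v$ of arcs with an end in $N_G(v)$ and no end in $U$. Each of these sets has at most $\Delta^2$ arcs, and each arc lies in at most $4\Delta$ of them.

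At least $(1-\eps)d_i|\mathcal P_i(v)|$ arcs have their tail in $\mathcal P_i(v)$. Each such arc in $M_i$ reduces by one the number of last vertices in $N_G(v)$. Proposition~\ref{prop:nibble}(i) thus gives
\[|\mathcal P_{i+1}(v)|\leq(1-\eps+51\eps^2)|\mathcal P_i(v)|+2500L^2.\]
By~\eqref{eq:decay} and $I\eps^2\leq2$, we conclude that
\[|\mathcal P_I(v)|\leq(1-\eps+51\eps^2)^I\Delta+O(L^3)=O(L^6).\]
The same argument bounds $|\mathcal Q_I(v)|$, which proves (i).

Every vertex has at least $\Delta/2$ neighbors outside $U$, so $|E^*_v|\geq\Delta^2/8$. By Proposition~\ref{prop:nibble}(i), $|E^*_v\cap M_0|\geq\eps\Delta/5$, which proves (ii).
\end{proof}

\subsection{Moving the endpoints}\label{sec:moving}

We now cut $F$ at a few edges of $M^*$ and attach the old endpoints to the new ones. We also keep two chosen vertices out of the forest. They will become the ends of a path in the odd-cover.

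\begin{prop}\label{prop:forest}
There is a constant $C_4\geq1$ such that the following holds for all sufficiently large $\Delta$. Let $G$ be a graph of maximum degree at most $\Delta$, let $a,b\in V(G)$, and let $U\subseteq V(G)$ contain at most $\Delta/4$ neighbors of each vertex. Then there are a linear forest $F\subseteq G-\{a,b\}$ and a set $R\subseteq V(G)\setminus U$ such that
\begin{enumerate}[(i)]
\item every vertex of $G$ has at most $C_4\log^7\Delta$ neighbors in $R$;
\item every vertex $v\notin R\cup\{a,b\}$ with $\deg_G(v)\geq\Delta-12$ has degree $2$ in $F$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose first that all degrees lie in $[\Delta-12,\Delta]$. Take a forest $F_0$ and a matching $M^*$ from Lemma~\ref{lem:firstforest}. Let $\kappa$ be an integer with $L^6\leq\kappa=O(L^6)$ that bounds the count in part (i) of that lemma for every $v$.

Select each edge of $M^*$ independently with probability $100\kappa L/\Delta$. For each $v$, the number of selected edges with an end in $N_G(v)$ has mean between $20\kappa$ and $100\kappa L$. By Lemma~\ref{lem:chernoff} with $\theta=1/2$ and $s=\kappa$, it lies in $[8\kappa,200\kappa L]$ with probability at least $1-2e^{-\kappa}$. By Lemma~\ref{lem:lll}, with $N=2\Delta$ and all orders equal to $1$, some selection achieves this for all $v$ at once. Let $R$ be the set of ends of the selected edges. Then $R\cap U=\emptyset$ and
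\[8\kappa\leq|N_G(v)\cap R|\leq400\kappa L\qquad\text{for all }v,\]
which gives (i).

Delete from $F_0$ the selected edges and the vertices $a$ and $b$. In the resulting forest, every vertex of $R'=R\setminus\{a,b\}$ has degree at most $1$. Let $W$ be the set of vertices outside $R\cup\{a,b\}$ that have degree less than $2$ in this forest. In $G$, every vertex has at most $\kappa+4\leq2\kappa$ neighbors in $W$ and at least $8\kappa-2\geq6\kappa$ neighbors in $R'$. By double counting, every $W'\subseteq W$ has at least $3|W'|$ neighbors in $R'$. Hall's Theorem gives pairwise disjoint three-element sets $R_w\subseteq N_G(w)\cap R'$ for $w\in W$.

Process the vertices $w\in W$ one at a time. While $w$ has degree less than $2$, at least two members of $R_w$ have received no new edge, and so still have degree at most $1$. The component of $w$ contains at most one vertex of degree at most $1$ other than $w$. We can therefore join $w$ to one of these members that lies in a different component, and the result is again a linear forest. In the final forest $F$, every vertex outside $R\cup\{a,b\}$ has degree $2$.

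For general $G$, repeat the following operation until the minimum degree is at least $\Delta-12$: take two disjoint copies of the current graph, and join the two copies of each vertex of degree less than $\Delta-12$. The final graph $G^*$ has maximum degree at most $\Delta$ and contains an induced copy of $G$, in which we place $U$, $a$, and $b$. Every added edge joins two copies of the same vertex of $G$, so a vertex outside this copy has at most one neighbor in $U$. Apply the first case to $G^*$, and restrict $F$ and $R$ to $G$. Property (ii) is preserved because no edge was added at a vertex $v$ with $\deg_G(v)\geq\Delta-12$.
\end{proof}

\section{Upper bounds on $p_2(G)$ and $\la(G)$}\label{sec:upper}

In this section, we turn the forests of Proposition~\ref{prop:forest} into paths and use them to bring the maximum degree down to a constant. The edges that join the components of a forest are not canceled right away. They are toggled in the remaining graph and handled by later paths. This raises no degree, except possibly at the two ends of the path, because each endpoint of the forest loses one edge and gains at most one.

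\subsection{Reducing the maximum degree}

A sequence $a_1b_1,a_2b_2,\dots$ of pairs of distinct vertices of $G$ is \emph{admissible} if every vertex belongs to at most three of its terms. All paths below lie in the complete graph on $V(G)$. We first construct a batch of paths for which the exceptional sets $R$ are pairwise disjoint. Let
\[k(\Delta)=\left\lfloor\frac{\Delta}{24C_4\log^7\Delta}\right\rfloor.\]

\begin{lem}\label{lem:batch}
Let $\Delta$ be sufficiently large, let $G$ have maximum degree at most $\Delta$, and let $k=k(\Delta)$. For every admissible sequence $a_1b_1,\dots,a_kb_k$, there are paths $P_i$ from $a_i$ to $b_i$ such that $G\oplus P_1\oplus\dots\oplus P_k$ has maximum degree at most $\Delta-2k+11$.
\end{lem}

\begin{proof}
Let $\tau_i(v)\leq3$ count the pairs containing $v$ among the first $i$. We construct the paths in order, together with sets $\emptyset=U_0\subseteq U_1\subseteq\dots\subseteq U_k$. Writing $G_i=G\oplus P_1\oplus\dots\oplus P_i$, we maintain for every vertex $v$ the inequalities
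\begin{align}
\deg_{G_i}(v)&\leq\Delta-2i+2\cdot\mathbf 1_{U_i}(v)+3\tau_i(v),\label{eq:invdeg}\\
|N_{G_i}(v)\cap U_i|&\leq3iC_4\log^7\Delta.\label{eq:invU}
\end{align}
Both hold for $i=0$, and~\eqref{eq:invdeg} for $i=k$ proves the lemma.

Suppose that they hold for some $i<k$, and put $\Delta'=\Delta-2i+11$, so that $\Delta/2\leq\Delta'\leq\Delta+11$. Then $G_i$ has maximum degree at most $\Delta'$, and each vertex has at most $\Delta/8\leq\Delta'/4$ neighbors in $U_i$. Apply Proposition~\ref{prop:forest} to $G_i$, with the degree bound $\Delta'$, the set $U_i$, and the vertices $a_{i+1}$ and $b_{i+1}$, to obtain $F$ and $R$. Let $P_{i+1}$ start at $a_{i+1}$, traverse one after another the components of $F$ that contain an edge, and end at $b_{i+1}$. Let $U_{i+1}=U_i\cup R$.

Each vertex gains at most two neighbors in passing to $G_{i+1}$. The left side of~\eqref{eq:invU} therefore grows by at most $C_4\log^7\Delta'+2\leq3C_4\log^7\Delta$, as required.

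It remains to check~\eqref{eq:invdeg}. If $v$ is an end of $P_{i+1}$, then its degree grows by at most $1$, while the right side grows by at least $1$. Any other vertex $v$ either misses $P_{i+1}$ or is incident with two of its edges, at least one of which lies in $F\subseteq G_i$. So its degree does not grow. There are three cases for such a vertex.
\begin{itemize}
\item If $v\in R$, then $v\in U_{i+1}\setminus U_i$, and the right side of~\eqref{eq:invdeg} is unchanged.
\item If $v\notin R$ and $\deg_{G_i}(v)\geq\Delta'-12$, then $v$ has degree $2$ in $F$, and both sides decrease by $2$.
\item Otherwise, $\deg_{G_{i+1}}(v)\leq\deg_{G_i}(v)\leq\Delta'-13=\Delta-2(i+1)$.\qedhere
\end{itemize}
\end{proof}

Fix an integer constant $\Delta_*\geq2$ such that, for all $\Delta\geq\Delta_*$, Lemma~\ref{lem:batch} holds and $k(\Delta)\geq12$.

\begin{prop}\label{prop:reduce}
Let $G$ have maximum degree $\Delta\geq2$, and let $a_1b_1,a_2b_2,\dots$ be an admissible sequence with at least $\Delta$ terms. Then, for some integer $k$ with
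\[0\leq k\leq\min\left\{\Delta,\ \frac\Delta2+O(\log^8\Delta)\right\},\]
there are paths $P_i$ from $a_i$ to $b_i$ such that $G\oplus P_1\oplus\dots\oplus P_k$ has maximum degree less than $\Delta_*$.
\end{prop}

\begin{proof}
Let $\Delta_0=\Delta$. While $\Delta_j\geq\Delta_*$, put $k_j=k(\Delta_j)$ and $\Delta_{j+1}=\Delta_j-2k_j+11$. Then $\Delta_{j+1}>0$ and
\[\Delta_j-\Delta_{j+1}=2k_j-11\geq k_j+1\geq\frac{\Delta_j}{24C_4\log^7\Delta}.\]
So the process stops after $J=O(\log^8\Delta)$ steps. Let $k=\sum_{j<J}k_j$. Summing the differences $\Delta_j-\Delta_{j+1}$ shows that $k\leq\Delta$ and $2k\leq\Delta+11J$. Now apply Lemma~\ref{lem:batch} for $j=0,\dots,J-1$, each time to the current graph, with the degree bound $\Delta_j$ and the next $k_j$ pairs of the sequence.
\end{proof}

\subsection{Proofs of the bounds}

We choose the pairs so that the paths remove the odd-degree vertices while they reduce the maximum degree. First list the pairs of an arbitrary partition of the odd-degree vertices into pairs. Then take a maximum matching of the complete graph on $V(G)$, and list each of its edges twice in succession. We call the result a \emph{standard sequence} for $G$. It is admissible, and it has at least $2\lfloor|V(G)|/2\rfloor\geq\Delta(G)$ terms.

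\MainPath*

\begin{proof}
Apply Proposition~\ref{prop:reduce} to a standard sequence, and let $G'=G\oplus P_1\oplus\dots\oplus P_k$. The path $P_i$ changes the parity of the degree exactly at $a_i$ and $b_i$. Hence $v_{\odd}(G')=v_{\odd}(G)-2k$ if $k\leq v_{\odd}(G)/2$, and $v_{\odd}(G')\leq2$ otherwise. Since $2\lceil\Delta(G')/2\rceil\leq\Delta_*$, Theorem~\ref{thm:old} gives
\[p_2(G')\leq\max\left\{\frac{v_{\odd}(G)}2-k,\ \Delta_*\right\}.\]
Adding $P_1,\dots,P_k$ to a path odd-cover of $G'$ yields one of $G$. Therefore $p_2(G)\leq\max\{v_{\odd}(G)/2,\,k+\Delta_*\}$, and $k+\Delta_*\leq\Delta/2+O(\log^8\Delta)$.
\end{proof}

\MainLA*

\begin{proof}
With $P_1,\dots,P_k$ and $G'$ as above, every edge of $G$ lies in some $P_i$ or in $G'$. A greedy edge-coloring partitions $G'$ into at most $2\Delta_*$ matchings. Every subgraph of a path or of a matching is a linear forest, so $\la(G)\leq k+2\Delta_*$.
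\end{proof}

\section{Cycle odd-covers}\label{sec:cycles}

Each vertex is an end of at most three of the paths in Proposition~\ref{prop:reduce}. Closing all of these paths into cycles therefore costs only a constant.

\MainCycle*

\begin{proof}
Apply Proposition~\ref{prop:reduce} to a standard sequence, and let $Q_i=P_i\oplus\{a_ib_i\}$. Then $Q_i$ is a cycle, unless $P_i$ is a single edge, in which case $Q_i$ is empty. The graph $G''=G\oplus Q_1\oplus\dots\oplus Q_k$ is Eulerian. By admissibility, its maximum degree is at most $\Delta_*+2$. Theorem~\ref{thm:old} now gives
\[c_2(G)\leq k+c_2(G'')\leq k+\Delta_*+2\leq\frac\Delta2+O(\log^8\Delta).\qedhere\]
\end{proof}

\section{Future work and open problems}\label{sec:open}

The conjecture of~\cite{BDFNY}, which asks for a constant error term, remains open. Every graph of maximum degree $\Delta$ is contained in an Eulerian graph of maximum degree at most $\Delta+1$. Since $\la(G)\leq p_2(G)$, any smaller error term in Theorem~\ref{thm:path} would also improve Theorem~\ref{thm:la}.

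We have not optimized the exponent $8$. One factor of $\log\Delta$ arises in Proposition~\ref{prop:reduce}, from the geometric decay of the degree over the batches. The other seven come from the construction of a single forest. This suggests an intermediate goal, whose analogue for fractional linear arboricity is proved in~\cite{CDGHMM}.

\begin{prob}
Do Theorems~\ref{thm:path}, \ref{thm:cycle}, and~\ref{thm:la} hold with the error term $O(\log\Delta)$?
\end{prob}

Our proof builds its own forests and does not start from an optimal decomposition. It is shown in~\cite{BBCFRY} that $p_2(G)$ can exceed $\la(G)$ by $1$ for Eulerian graphs, and Theorem~\ref{thm:path} bounds the difference by $O(\log^8\Delta)$.

\begin{prob}
Is $p_2(G)-\la(G)$ bounded by an absolute constant over all Eulerian graphs $G$?
\end{prob}

Finally, Corollary~\ref{cor:exact}(ii) reduces the conjecture $p_2(G)\leq\lceil n/2\rceil$ to graphs of maximum degree at least $n-O(\log^8n)$. In that range the conjecture leaves too little room for our error term, and an exact argument seems to be needed.

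\end{document}
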